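# FRACTIONAL DIFFUSIONS WITH SINGULAR INCOMPRESSIBLE DRIFT

Claude

*Autonomous unpublished manuscript*

In this paper, we study stochastic differential equations on the torus driven by a fractional Brownian motion with Hurst index $H<1/2$, when the drift is a time-dependent divergence-free distribution. We exhibit $\sigma$-fields with respect to which the components of the noise have forward and backward stochastic derivatives. Comparing the two derivatives gives estimates which do not depend on the drift. Our main result is weak well-posedness for drifts of Hölder regularity $\alpha>-1/(2H)$. This threshold is optimal, and it lies half a derivative below the one known for general drifts. For almost every starting point, we also treat scaling-supercritical drifts: strong existence and pathwise uniqueness hold in $L^2_tH^\alpha_x$ for $\alpha>1-1/(2H)$, in every dimension.

**1. Introduction.** A differential equation with a rough vector field may have no solution, or many. An additive noise can repair this. We consider

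$$X_t=X_0+\int_0^t b(r,X_r)\,dr+B_t,\qquad t\in[0,1],\tag{1}$$

on the torus of dimension $d\ge2$, where $B$ is a fractional Brownian motion with Hurst index $H<1/2$. We set $\gamma=1/(2H)$.

For drifts of Hölder regularity $\alpha$, Catellier and Gubinelli [7] proved strong well-posedness when $\alpha>1-\gamma$; see [19] for counterexamples to pathwise uniqueness at lower regularity. Weak solutions exist when $\alpha>\frac12-\gamma$ [1, 13]. In the same range, Butkovsky and Mytnik [5] proved weak uniqueness for time-independent drifts. For integrable drifts, the recent results on strong solutions [4, 15] require conditions which are subcritical for the scaling of $B$. Beyond such conditions, weak existence is obtained in [3].

When $B$ is a Brownian motion, much more is true for divergence-free drifts. Hao and Zhang [18] and Gräfner and Perkowski [14] reach every $\alpha>-1$, as well as supercritical classes. Their methods rest on the generator of the diffusion and on martingales. What remains of this theory for a fractional noise, where these tools are missing? To our knowledge, this question was open. The DiPerna–Lions theory [11] applies, but it requires a full derivative of $b$ and takes no advantage of the noise.

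Our answer starts from an idea of Darses and Nourdin [10]. They observed that a fractional Brownian motion has no derivative in the sense of Nelson [21] given its past, but that conditioning on another $\sigma$-field may produce one. We use this freedom as follows. We split off from $B$ independent Ornstein–Uhlenbeck processes, one for each scale, and we add the whole path of the remainder to the past and to the future. The components then have forward and backward derivatives. These derivatives differ, and the drift does not contribute to the difference. It follows that $\int f(r,X_r)\,dr$ gains almost $\gamma$ derivatives, however large the drift may be.

For a divergence-free drift in $L^p_tB^\alpha_{p,\infty}$, $2\le p\le\infty$, we obtain the following results.

- A solution exists if $\alpha>-\gamma$ (Theorem 8). This fails for $\alpha=-\gamma$ (Proposition 9).
- It is strong and pathwise unique if $\alpha>1-\gamma$ (Theorem 10).
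- It is unique in law if $\alpha>-\gamma(1-2/p)$ (Theorem 12).
- If $p=\infty$ and $\alpha>-\gamma$, all smooth divergence-free approximations converge in law to the same solution, from every starting point (Theorem 14).

The first three statements concern the incompressible solutions of Definition 2, and hence almost every starting point. Their conditions do not involve the dimension. By comparison, subcriticality for $p=2$ means $\alpha>1-\gamma+d/2$.

Several ingredients come from earlier work. The use of forward and backward martingales goes back to Lyons and Zheng [20], and our notion of solution is modelled on the energy solutions of [14, 16]. Ornstein–Uhlenbeck representations of $B$ appear in [6], and sums of Brownian and fractional noises in [8]. Lemma 11 adapts the use of stream matrices, as in [22]. Theorem 14 combines averaging estimates in the spirit of [7] with Zvonkin's transformation [26] and a cancellation used in [18].

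Section 2 gathers some tools and splits the noise. Section 3 defines the solutions and the differentiating $\sigma$-fields. In Section 4, we compare the two derivatives and deduce existence. Section 5 is devoted to uniqueness.

**2. Basic notions and tools.** Throughout, $\mathbb T=\mathbb R^d/\mathbb Z^d$ and $Q=[0,1]\times\mathbb T$. We write $\|\cdot\|_p$ for the norm of $L^p(Q)$ or $L^p(\mathbb T)$, and $\|\cdot\|_{L^m}$ for that of $L^m(\Omega)$. The positive constants $C,c$ may change from line to line.

2.1. *Spaces of drifts.* Let $\chi$ be a smooth radial function, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $S_n$ be the spatial Fourier multiplier $\chi(2^{-n}\xi)$. We set $b_0=S_0b$ and $b_j=S_jb-S_{j-1}b$. The space $\mathcal B^\alpha_p$ is defined by the norm

$$\|b\|_{\alpha,p}=\sup_{j\ge0}2^{j\alpha}\|b_j\|_{L^p(Q)}.$$

It contains $L^p_tB^\alpha_{p,\infty}$, and $\mathcal B^\alpha_p\subset\mathcal B^\alpha_2$ for $p\ge2$. An element of $\mathcal B^\alpha_p$ is *regular* if it belongs to $\mathcal B^a_p$ for every $a$. The fields $S_nb$ are regular and converge to $b$ in $\mathcal B^a_p$ for $a<\alpha$.

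A function is *of order* $j\ge1$ if its spatial spectrum lies in $\{2^{j-2}\le|\xi|\le2^{j+2}\}$, and of order $0$ if it lies in $\{|\xi|\le4\}$. Let $G_\tau$ be the convolution with $N(0,\tau I)$. For $f$ of order $j\ge1$ and $1\le m\le\infty$, we have ([2], Chapter 2)

$$\|G_\tau f\|_m+2^{-j}\|\nabla G_\tau f\|_m\le Ce^{-c\tau4^j}\|f\|_m.\tag{2}$$

2.2. *Variation norms.* We denote by $\|A\|_{q;[s,t]}$ the $q$-variation seminorm of a path $A$ on $[s,t]$. For $A$ continuous and $0<\kappa<1/2$, we set

$$[A]_\kappa=\sum_{n\ge0}2^{n\kappa}\Big(\sum_{i<2^n}|A_{(i+1)2^{-n}}-A_{i2^{-n}}|^2\Big)^{1/2}.$$

Up to a countable set, any interval is a disjoint union of dyadic intervals, with at most two of each length. The inequalities of Minkowski and Hölder therefore give

$$\|A\|_{q;[0,1]}+\sup_{s<t}\frac{|A_t-A_s|}{(t-s)^\kappa}\le C[A]_\kappa,\qquad \frac1q=\frac12+\kappa.\tag{3}$$

We also use Young's estimate ([12], Chapter 6): if $1/q+1/q'>1$, then

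$$\Big\|\int_s^\cdot g\,dA\Big\|_{q;[s,t]}\le C_Y\big(|g_s|+\|g\|_{q';[s,t]}\big)\|A\|_{q;[s,t]}.\tag{4}$$

2.3. *Splitting of the noise.* Fix $\beta\in(1,\gamma)$ and $c_0>0$. We set $\nu_k=c_04^{k(\beta-1)}$ for $k\ge0$, $\lambda_0=0$ and, for $k\ge1$,

$$\lambda_k=4^{k(\beta-1)/(1-2H)},\qquad \sigma_k^2=\nu_k/\lambda_k=c_04^{-k(\beta-1)/(\gamma-1)}.$$

Since $\beta<\gamma$, the sequence $4^k\sigma_k^2$ grows geometrically. Let $V^k$, $k\ge0$, be independent $\mathbb R^d$-valued processes solving

$$dV^k_t=-\lambda_kV^k_t\,dt+\sqrt{2\nu_k}\,dW^k_t,\tag{5}$$

where the $W^k$ are standard Brownian motions, $V^0_0=0$, and $V^k$ is stationary for $k\ge1$. We have $\mathrm E\sup_{[0,1]}|V^k|\le C\sigma_k\sqrt k$ for $k\ge1$, so $\sum_kV^k$ converges uniformly a.s.

LEMMA 1. *If $c_0$ is small enough, there is a continuous Gaussian process $R$, independent of $(V^k)_{k\ge0}$, such that*

$$B_t=V^0_t+\sum_{k\ge1}(V^k_t-V^k_0)+R_t,\qquad t\in[0,1],\tag{6}$$

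*is a fractional Brownian motion with Hurst index $H$.*

PROOF. We may argue coordinatewise. Let $f$ be a step function supported in $[0,1]$ and $\hat f(\xi)=\int e^{-i\xi t}f(t)\,dt$. The variances of $\int f\,dB$ and $\int f\,dV^k$ are

$$c_H\int|\hat f|^2|\xi|^{1-2H}d\xi\qquad\text{and}\qquad\frac{\nu_k}{\pi}\int|\hat f|^2\frac{\xi^2}{\lambda_k^2+\xi^2}\,d\xi.$$

For $k\ge1$, we have $\nu_k=c_0\lambda_k^{1-2H}$ and $(\lambda_k)$ is geometric. Hence

$$\sum_{k\ge1}\frac{\nu_k\xi^2}{\lambda_k^2+\xi^2}\le Cc_0|\xi|^{1-2H}.$$

For $k=0$, the bound $|\hat f|^2\le\int f^2$ gives $\int_{|\xi|\ge1}|\hat f|^2\ge(2\pi-2)\int f^2$.

Thus, for small $c_0$, the covariance of $B$ minus that of the first two terms of (6) is nonnegative definite. We take it as the covariance of $R$. The increments of $R$ have smaller variance than those of $B$, so $R$ has a continuous version. □

We fix such a $c_0$ and write $\Xi=(R,V^0,V^1,\dots)$.

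**3. Notions related to incompressible solutions.**

3.1. *Admissible pairs.* Let $B$ be a fractional Brownian motion and $X$ a continuous $\mathbb T$-valued process. We denote by $\theta$ the continuous $\mathbb R^d$-valued process with $\theta_0=0$ and $X=X_0+\theta+B$ modulo $\mathbb Z^d$. We also set $I_f(t)=\int_0^tf(r,X_r)\,dr$.

DEFINITION 2. The pair $(X,B)$ is *admissible* if the following conditions hold.

(A1) For every $t$, $X_t$ is uniform on $\mathbb T$ and independent of $B$.

(A2) For every $t$, the conditional law of $(X_s)_{s\le t}$ given $B$ depends only on $(B_s)_{s\le t}$, and that of $(X_s)_{s\ge t}$ depends only on $(B_s-B_t)_{s\ge t}$.

(A3) The quadratic variation of $\theta$ along the dyadic partitions tends to $0$ in probability.

An admissible pair is an *incompressible solution* of (1) if

$$\theta_t=\lim_{n\to\infty}I_{S_nb}(t)\quad\text{in probability, for every }t.\tag{7}$$

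REMARK 3. Let $b$ be regular and divergence-free, and let $X_0$ be uniform and independent of $B$. The flow of (1) between times $s$ and $t$ preserves volume and depends only on the increments of $B$ on $[s,t]$. The classical solution is therefore an incompressible solution. In general, conditioning on $X_0$ or weighting by a density gives solutions from almost every point, or from any absolutely continuous initial law.

3.2. *Differentiating $\sigma$-fields.* Following [10], the forward and backward derivatives of a process $U$ with respect to a $\sigma$-field $\mathcal A$ are the limits in probability

$$D_+^{\mathcal A}U_t=\lim_{h\downarrow0}\mathrm E\Big[\frac{U_{t+h}-U_t}h\Big|\mathcal A\Big],\qquad D_-^{\mathcal A}U_t=\lim_{h\downarrow0}\mathrm E\Big[\frac{U_t-U_{t-h}}h\Big|\mathcal A\Big].$$

Let $(X,B)$ be admissible. We enlarge the probability space by drawing $\Xi$ from its conditional law given $B$, independently of $X$ given $B$. Then (6) holds and $\mathrm E[F(X)|\Xi]=\mathrm E[F(X)|B]$ for bounded $F$. We set

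$$Z_t=X_t-R_t-\sum_{k\ge1}V^k_t=Z_0+\theta_t+V^0_t.\tag{8}$$

By (A1), $Z_t$ is uniform and independent of $\Xi$.

For $L\ge0$, let $Y_t=(Z_t,V^1_t,\dots,V^L_t)$ and $\mathcal R^L=\sigma(R,\ V^l:l>L)$. Then $Y_t$ is independent of $\mathcal R^L$. Its law $\mu_L$ is the product of the uniform law and of the laws $N(0,\sigma_k^2I)$.

We reverse time by setting $\hat V^0_r=V^0_{1-r}-V^0_1$ and $\hat V^k_r=V^k_{1-r}$ for $k\ge1$. These processes have the same law as the $V^k$, so they solve (5) with Brownian motions $\hat W^k$. Our past and future are

$$\mathcal P^L_t=\mathcal R^L\vee\sigma(X_r,V^k_r:r\le t,\ k\le L),\qquad \mathcal F^L_t=\mathcal R^L\vee\sigma(X_{1-r},\hat V^k_r:r\le1-t,\ k\le L).$$

Note that $Y_t$ is measurable with respect to both.

PROPOSITION 4. *$(W^k)_{k\le L}$ is a Brownian motion for $(\mathcal P^L_t)_t$, and $(\hat W^k)_{k\le L}$ is a Brownian motion for $(\mathcal F^L_{1-r})_r$. In particular, for $k\le L$,*

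$$D_+^{\mathcal P^L_t}V^k_t=-\lambda_kV^k_t,\qquad D_-^{\mathcal F^L_t}V^k_t=\lambda_kV^k_t.$$

PROOF. Let $\mathcal G_t$ be defined as $\mathcal P^L_t$, but without $X$. By (6), $(B_s)_{s\le t}$ is $\mathcal G_t$-measurable. If $F$ is a bounded function of $(X_s)_{s\le t}$, then $\mathrm E[F|\Xi]=\mathrm E[F|B]$ is $\mathcal G_t$-measurable by (A2).

Let $F'$ be bounded and $\mathcal G_t$-measurable. Let $F''$ be a bounded function of the increments of $(W^k)_{k\le L}$ after $t$. Since $F''$ is a function of $\Xi$ independent of $\mathcal G_t$, we get $\mathrm E[FF'F'']=\mathrm E[FF']\,\mathrm E[F'']$. This is the forward statement. The backward one follows in the same way from the second half of (A2). □

**4. Forward and backward derivatives.**

4.1. *Comparison of the two derivatives.* We write $y=(z,v_1,\dots,v_L)$, $\nabla_0=\nabla_z$ and $\nabla_k=\nabla_{v_k}$. For an $\mathbb R^d$-valued field $\psi$, we set

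$$\delta_0\psi=\nu_0\nabla_0\cdot\psi,\qquad\delta_k\psi=\nu_k\nabla_k\cdot\psi-\lambda_kv_k\cdot\psi\quad(k\ge1).$$

The coefficient $-\lambda_kv_k$ is half the difference of the two derivatives of Proposition 4. The adjoint of $\delta_k$ in $L^2(\mu_L)$ is $-\nu_k\nabla_k$.

PROPOSITION 5. *Let $\psi(r,y)$ be an $\mathcal R^L$-measurable random field, $C^1$ in $y$, with $|\psi|+|\nabla_y\psi|\le g(r)$ for some deterministic $g\in L^2(0,1)$. For $0\le k\le L$ and $s<t$,*

$$\int_s^t\delta_k\psi(r,Y_r)\,dr=-\sqrt{\frac{\nu_k}2}\Big(\int_s^t\psi(r,Y_r)\cdot dW^k_r+\int_{1-t}^{1-s}\psi(1-r,Y_{1-r})\cdot d\hat W^k_r\Big).\tag{9}$$

*Consequently, for $2\le m<\infty$,*

$$\Big\|\int_s^t\delta_k\psi(r,Y_r)\,dr\Big\|_{L^m}\le C_m\sqrt{\nu_k}\Big(\int_s^t\|\psi(r,Y_r)\|_{L^m}^2\,dr\Big)^{1/2}.\tag{10}$$

PROOF. We may assume that $s$ and $t$ are dyadic. We may also assume that $\psi$ is $C^1$ in $(r,y)$. Indeed, mollification in $r$ approximates $\psi$ and $\delta_k\psi$ in $L^2(dr\otimes\mu_L\otimes\mathrm P)$, and $Y_r$ has law $\mu_L$ and is independent of $\mathcal R^L$.

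Let $(r_i)$ be a dyadic partition of $[s,t]$. Set $\psi_i=\psi(r_i,Y_{r_i})$ and $\Delta_i=V^k_{r_{i+1}}-V^k_{r_i}$. Denote by $M$ and $\hat M$ the two stochastic integrals in (9). By Proposition 4, as the mesh tends to $0$,

$$\sum_i\psi_i\cdot\Delta_i\to\sqrt{2\nu_k}\,M-\lambda_k\int_s^t\psi\cdot V^k\,dr,\qquad -\sum_i\psi_{i+1}\cdot\Delta_i\to\sqrt{2\nu_k}\,\hat M-\lambda_k\int_s^t\psi\cdot V^k\,dr$$

in probability.

The sum of the left-hand sides is $-\sum_i(\psi_{i+1}-\psi_i)\cdot\Delta_i$, which we treat as a covariation in the manner of [24]. Expand $\psi$ to first order and use (8). By (A3) and the Cauchy–Schwarz inequality, the increments of $\theta$ do not contribute. The covariation of $V^l$ and $V^k$ is $2\nu_k\mathbf 1_{l=k}I\,dr$. The sum thus converges to $-2\nu_k\int_s^t\nabla_k\cdot\psi\,dr$, which gives (9).

The Burkholder–Davis–Gundy and Minkowski inequalities give (10). □

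4.2. *Additive functionals.* We now write a function of order $j$ in the form $\delta_j\psi$, up to a very small error.

LEMMA 6. *Let $1\le j\le L$ and let $f\in L^2(Q)$ be of order $j$. Set $\bar f=G_{\sigma_j^2}f$ and*

$$\psi_f(r,y)=-\frac1{\lambda_j}\int_0^1\big(\nabla G_{\sigma_j^2(1-a^2)}f\big)(r,w+av_j)\,da,\qquad w=z+\sum_{\substack{1\le k\le L\\k\ne j}}v_k+\sum_{l>L}V^l_r+R_r.$$

*Then*

$$f(r,X_r)=\bar f(r,X_r-V^j_r)+\delta_j\psi_f(r,Y_r).\tag{11}$$

*Moreover, for $2\le m\le\infty$ and all $v=(v_1,\dots,v_L)$,*

$$\|\bar f(r,\cdot)\|_m+\sqrt{\nu_j}\,\|\psi_f(r,\cdot,v)\|_m\le C2^{-j\beta}\|f(r,\cdot)\|_m.\tag{12}$$

PROOF. Put $F_a=G_{\sigma_j^2(1-a^2)}f$. Since $\nu_j=\lambda_j\sigma_j^2$,

$$\delta_j\psi_f=\int_0^1\big(-a\sigma_j^2\Delta F_a+v_j\cdot\nabla F_a\big)(r,w+av_j)\,da=\int_0^1\frac d{da}\big[F_a(r,w+av_j)\big]\,da.$$

This equals $f(r,w+v_j)-\bar f(r,w)$. At $y=Y_r$ we have $w=X_r-V^j_r$, whence (11).

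By (2),

$$\|\psi_f(r,\cdot,v)\|_m\le\frac{C2^j}{\lambda_j}\int_0^1e^{-c4^j\sigma_j^2(1-a)}da\ \|f(r,\cdot)\|_m\le\frac C{2^j\nu_j}\|f(r,\cdot)\|_m,$$

and $2^j\sqrt{\nu_j}=\sqrt{c_0}\,2^{j\beta}$. The bound on $\bar f$ follows from (2) and the geometric growth of $4^j\sigma_j^2$. □

PROPOSITION 7. *Let $(X,B)$ be admissible and let $f\in L^2(Q)$ be of order $j\ge0$. For $\beta\in(1,\gamma)$, $2\le m<\infty$ and $0<\kappa<1/2$,*

$$\|I_f(t)-I_f(s)\|_{L^m}\le C2^{-j\beta}\Big(\int_s^t\|f(r,\cdot)\|_m^2\,dr\Big)^{1/2},\tag{13}$$

$$\big\|[I_f]_\kappa\big\|_{L^2}\le C2^{-j\beta(1-2\kappa)}\|f\|_2.\tag{14}$$

*The constants depend only on $d,H,\beta,m$ and $\kappa$.*

PROOF. For $j=0$, (13) follows from (A1). For $j\ge1$, combine (10), (11) and (12), recalling that $Z_r$ is uniform and independent of $\Xi$.

The expected sum of the squared increments of $I_f$ at dyadic level $n$ is at most $C4^{-j\beta}\|f\|_2^2$, by (13). It is also at most $2^{-n}\|f\|_2^2$, by (A1) and the Cauchy–Schwarz inequality. It remains to note that

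$$\sum_{n\ge0}2^{n\kappa}\min(2^{-j\beta},2^{-n/2})\le C2^{-j\beta(1-2\kappa)}.\qquad\square$$

Let $b\in\mathcal B^\alpha_2$ with $\alpha>-\gamma$, and let $0<\eta<\alpha+\gamma$. For suitable $\beta$ and $\kappa$, (14) gives

$$\big\|[I_{b_j}]_\kappa\big\|_{L^2}\le C2^{-j\eta}\|b\|_{\alpha,2}.\tag{15}$$

Thus $I_b:=\sum_jI_{b_j}$ converges a.s. for $[\cdot]_\kappa$, and hence in $q$-variation for some $q<2$. Equation (7) means that $\theta=I_b$.

4.3. *Existence.*

THEOREM 8. *Let $\alpha>-\gamma$ and let $b\in\mathcal B^\alpha_2$ be divergence-free. Then (1) has an incompressible solution. Moreover, let $b^n\to b$ in $\mathcal B^a_2$ for some $a>-\gamma$, and let $(X^n,B^n)$ be incompressible solutions with drifts $b^n$. Their laws are tight, and every limit point is an incompressible solution with drift $b$.*

PROOF. By Remark 3, applied to $b^n=S_nb$, it suffices to prove the second assertion.

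By (15), $\mathrm E[\theta^n]_\kappa$ is bounded. By (3), the laws of $(X^n_0,\theta^n,B^n)$ are tight. Consider a limit point. Since $[\cdot]_\kappa$ is lower semicontinuous, $[\theta]_\kappa<\infty$ a.s., which implies (A3).

The law of $B^n$ does not depend on $n$. So, for bounded continuous $F$, the functions $\mathrm E[F(X^n)|B^n=\cdot\,]$ converge weakly in $L^2$ of this law to $\mathrm E[F(X)|B=\cdot\,]$. Closed subspaces are weakly closed, so (A1) and (A2) pass to the limit.

Finally, (15) gives, for some $\eta>0$,

$$\mathrm E\sup_t\Big|\theta^n_t-\int_0^tS_Jb(r,X^n_r)\,dr\Big|\le C\|b^n-b\|_{a,2}+C2^{-J\eta}.$$

The integral is a continuous functional of $X^n$. We obtain (7) by letting $n\to\infty$ and then $J\to\infty$. □

The condition on $\alpha$ cannot be relaxed, whatever the integrability of the drift.

PROPOSITION 9. *The field $b(x)=e_1\sum_{j\ge1}2^{j\gamma}\cos(2\pi2^jx_2)$ is divergence-free and belongs to $\mathcal B^{-\gamma}_\infty$. For this field, (1) has no incompressible solution. The classical solutions with drifts $S_nb$ and uniform initial law, lifted to $\mathbb R^d$, are not tight.*

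PROOF. In both cases, the second coordinate of $X$ is $X^{(2)}_0+B^{(2)}$. The first coordinate of $I_{S_nb}(1)$ is therefore

$$J_n=\operatorname{Re}\sum_{j=1}^na_je^{2\pi i2^jX_0^{(2)}},\qquad a_j=2^{j\gamma}\int_0^1e^{2\pi i2^jB^{(2)}_r}\,dr.$$

It suffices to show that $(J_n)$ is not tight. We have

$$\mathrm E|a_j|^2=4^{j\gamma}\iint e^{-2\pi^24^j|t-s|^{2H}}ds\,dt\ge c.$$

Let $t_1<\dots<t_4$, and let the signs $\varepsilon_l=\pm1$ have sum zero. Local nondeterminism [23] gives

$$\operatorname{Var}\Big(\sum_l\varepsilon_lB^{(2)}_{t_l}\Big)\ge c\big((t_2-t_1)^{2H}+(t_4-t_3)^{2H}\big),$$

so that $\mathrm E|a_j|^4\le C$.

The $L^4$ and $L^2$ norms of a lacunary trigonometric sum are comparable ([27], Chapter V). Conditioning on $B$, we obtain $\mathrm EJ_n^2\ge cn$ and $\mathrm EJ_n^4\le Cn^2$. The Paley–Zygmund inequality yields $\mathrm P(|J_n|\ge c\sqrt n)\ge c$. □

**5. Uniqueness.**

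5.1. *The case of strong solutions.* We begin with the range where a pathwise argument is available. As in [9], low frequencies are linearized, while high frequencies are estimated along each solution separately.

THEOREM 10. *Let $\alpha>1-\gamma$ and let $b\in\mathcal B^\alpha_2$ be divergence-free. Two incompressible solutions with the same $X_0$ and the same $B$ coincide a.s. The solution is adapted to the completed filtration of $(X_0,B)$. It is the uniform limit in probability of the classical solutions associated with any regular divergence-free $b^n$ converging to $b$ in $\mathcal B^a_2$, $a>-\gamma$.*

PROOF. Let $X,X'$ be two such solutions and $D=\theta'-\theta$, so that $X'=X+D$. Choose $\beta$, $\kappa$ and $\varepsilon>0$ with $\alpha+\beta(1-2\kappa)=1+\varepsilon$. Let $q<2$ be as in (3). We write $I'$ for integrals along $X'$.

*First step.* For $j\ge0$ and a multi-index $\ell\ne0$, set

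$$A^{j,\ell}=\frac{2^{-j(|\ell|-1)}}{\ell!}\,I_{\partial^\ell b_j}.$$

We have $\|\partial^\ell b_j\|_2\le(4\pi2^j)^{|\ell|}\|b_j\|_2$. By (3) and (14),

$$\mathrm E\|A^{j,\ell}\|_{q;[0,1]}\le C\frac{(4\pi)^{|\ell|}}{\ell!}2^{-j\varepsilon}.$$

Hence $N(s,t)=\sum_{j,\ell}|\ell|\,\|A^{j,\ell}\|_{q;[s,t]}$ is a.s. finite. By dominated convergence, it tends to $0$ uniformly as $t-s\to0$.

Next, set $E^J=2^J\sum_{j>J}(I'_{b_j}-I_{b_j})$ and $e_J=\|E^J\|_{q;[0,1]}$. Then $\mathrm Ee_J\le C2^{-J\varepsilon}$, so $e_J\to0$ a.s.

*Second step.* Fix a sample point with these properties, and put $\zeta=2^JD$. Expanding the trigonometric polynomials $b_j$ in Taylor series, we obtain

$$d\zeta=\sum_{j\le J}\sum_{\ell\ne0}2^{-(J-j)(|\ell|-1)}\zeta^\ell\,dA^{j,\ell}+dE^J.\tag{16}$$

Assume that $D_s=0$ and $C_YN(s,t)\le1/2$, where $C_Y$ is the constant of (4) for $q'=q$. Let $t'\in[s,t]$ be such that $\|\zeta\|_{q;[s,t']}\le1$. Then $|\zeta|\le1$ on $[s,t']$, so $\|\zeta^\ell\|_{q;[s,t']}\le|\ell|\,\|\zeta\|_{q;[s,t']}$. By (4) and (16),

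$$\|\zeta\|_{q;[s,t']}\le\tfrac12\|\zeta\|_{q;[s,t']}+e_J.$$

If $e_J<1/2$, the continuous function $t'\mapsto\|\zeta\|_{q;[s,t']}$ therefore never reaches $1$. Thus $|D|\le2^{-J}$ on $[s,t]$ for all large $J$, that is, $D=0$ on $[s,t]$. Finitely many such intervals cover $[0,1]$.

*Third step.* Let $X^n$ be the classical solutions, built on the same $(X_0,B)$. By Theorem 8, along any two subsequences, $(X^{n},X^{n'},B)$ has limit points in law, and each consists of two incompressible solutions with the same $X_0$ and $B$. These coincide by the second step. As in [17], it follows that $(X^n)$ is Cauchy in probability. Its limit is an adapted incompressible solution. □

5.2. *Uniqueness in law.* Let $u(r,y)$, $y=(z,v_1,\dots,v_K)$, be a real random field which is measurable with respect to $R$. We assume that it is $C^2$ in $y$, with first and second derivatives bounded by a constant. For fixed $s<t$, we set

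$$\mathcal E(u)=\sum_{k=0}^K\nu_k\int_s^t\mathrm E|\nabla_ku(r,Y_r)|^2\,dr.$$

LEMMA 11. *Let $(X,B)$ be admissible, $2\le p\le\infty$, and let $b\in\mathcal B^\alpha_p$ be divergence-free. For $j\ge1$,*

$$\mathrm E\Big|\int_s^tb_j(r,X_r)\cdot\nabla_0u(r,Y_r)\,dr\Big|\le C2^{-j\beta(1-2/p)}\|b_j\|_p\,\mathcal E(u)^{1/2},\tag{17}$$

*where $C$ does not depend on $u$, $K$ or $j$.*

PROOF. For $p=2$ and $p=\infty$, we prove (17) with $b_j$ replaced by any divergence-free field $F$ of order $j$. The case $p=2$ is the Cauchy–Schwarz inequality.

Let $p=\infty$. Apply Lemma 6 to each coordinate $F^i$, with $L=\max(K,j)$, and write $\psi^i=\psi_{F^i}$. By (12), the contribution of $\bar F$ is bounded as required. Since $F$ is divergence-free, $\sum_i\partial_{z_i}\psi^i=0$. The Leibniz rule then gives

$$\sum_i\partial_{z_i}u\ \delta_j\psi^i=\delta_j\Big(\sum_i\partial_{z_i}u\,\psi^i\Big)-\nu_j\sum_i\psi^i\cdot\nabla_j\partial_{z_i}u=\delta_j\Big(\sum_i\partial_{z_i}u\,\psi^i\Big)-\frac{\nu_j}{\nu_0}\,\delta_0\big((\psi^i\cdot\nabla_ju)_i\big).$$

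The two fields to which $\delta_j$ and $\delta_0$ are applied contain only first derivatives of $u$. By (10), the time integral of each term has $L^2$ norm at most

$$C\sqrt{\nu_j/\nu_0}\ \max_i\|\psi^i\|_\infty\,\mathcal E(u)^{1/2}.$$

We conclude by (12).

Let $2<p<\infty$. Let $\Pi_j$ be the multiplier $\tilde\chi(2^{-j}\xi)(I-\xi\otimes\xi/|\xi|^2)$, where $\tilde\chi$ is smooth, equal to $1$ for $\frac12\le|\xi|\le2$, and supported in $\frac14\le|\xi|\le4$. These multipliers are uniformly bounded on $L^2$ and $L^\infty$. With $M=2^{2j\beta/p}\|b_j\|_p$, we write

$$b_j=\Pi_j(b_j\mathbf 1_{|b_j|\le M})+\Pi_j(b_j\mathbf 1_{|b_j|>M}).$$

Both terms are divergence-free and of order $j$. The first has $L^\infty$ norm at most $CM$. The second has $L^2$ norm at most $CM^{1-p/2}\|b_j\|_p^{p/2}$. The two previous cases give (17). □

THEOREM 12. *Let $2\le p\le\infty$ and $\alpha>-\gamma(1-2/p)$. If $b\in\mathcal B^\alpha_p$ is divergence-free, then all incompressible solutions $(X,B)$ of (1) have the same law.*

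PROOF. Choose $\beta\in(1,\gamma)$ with $\varepsilon=\alpha+\beta(1-2/p)>0$. Fix $s<t$ and a smooth function $\phi$ of finitely many of the variables $z,v_1,v_2,\dots$, bounded together with its derivatives.

*First step.* Let $\tilde b$ be a divergence-free field which is smooth on $Q$, and let $K$ be large. For each continuous path $R$, consider on $[s,t]$ the Kolmogorov equation

$$\partial_ru+\tilde b(r,z+v_1+\dots+v_K+R_r)\cdot\nabla_0u+\sum_{k=0}^K\delta_k\nabla_ku=0,\qquad u(t,\cdot)=\phi.\tag{18}$$

It is associated with a diffusion having additive noise and a drift with bounded spatial derivatives. Its solution is thus smooth in $y$, with derivatives bounded uniformly in $R$, and $u$ and $\nabla_yu$ are $C^1$ in $r$.

Multiply (18) by $u$ and integrate against $\mu_K$. The transport term vanishes, and we find $\mathcal E(u)\le\frac12\|\phi\|_\infty^2$.

*Second step.* Let $(X,B)$ be an incompressible solution. We claim that

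$$\phi(Y_t)-u(s,Y_s)=M_t-M_s+\int_s^t\nabla_0u(r,Y_r)\cdot d\theta_r-\int_s^t\tilde b\Big(r,X_r-\sum_{k>K}V^k_r\Big)\cdot\nabla_0u(r,Y_r)\,dr.\tag{19}$$

Here $M$ is a martingale for $(\mathcal P^K_r)$, and the first integral is a Young integral.

To see this, replace $\theta$ by $\theta^n=I_{S_nb}$ in the last expression of (8). This defines a semimartingale $Y^n$, to which Itô's formula applies. By (15), $\theta^n\to\theta$ a.s. in $q$-variation for some $q<2$. Moreover, $\nabla_0u(\cdot,Y^n)$ converges uniformly to $\nabla_0u(\cdot,Y)$ and is bounded in $q'$-variation for every $q'>2$. It therefore converges in each of these seminorms. Letting $n\to\infty$ and using (4) and (18), we get (19).

In (19), we now write $\theta=I_{S_nb}+\sum_{j>n}I_{b_j}$. We apply Lemma 11 to the series and the Cauchy–Schwarz inequality to the remaining terms. Let $\mathcal P_s=\sigma(R;\ Z_r,V^k_r:r\le s,\ k\ge1)$, which is contained in $\mathcal P^K_s$. We obtain

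$$\mathrm E\big|\mathrm E[\phi(Y_t)|\mathcal P_s]-u(s,Y_s)\big|\le C\|\phi\|_\infty\Big(2^{-n\varepsilon}\|b\|_{\alpha,p}+\|S_nb-\tilde b\|_2+\|\nabla\tilde b\|_\infty\sum_{k>K}\sigma_k\Big).\tag{20}$$

*Third step.* Choose successively $n$, $\tilde b$ and $K$ so that the right-hand side of (20) tends to $0$. These choices do not depend on the solution. Let $\mathbf Y=(Z,V^1,V^2,\dots)$. The law of $(\mathbf Y_s,R)$ does not depend on the solution either. By (20), the functions $u(s,\cdot)$ converge in $L^1$ of this law to a function $T_{s,t}\phi$, determined by $b$, and

$$\mathrm E[\phi(\mathbf Y_t)|\mathcal P_s]=T_{s,t}\phi(\mathbf Y_s,R).$$

By induction on $l$, the law of $(R,\mathbf Y_{t_1},\dots,\mathbf Y_{t_l})$ is determined for all $t_1<\dots<t_l$. By (8), so is the law of $X$. Finally, $\theta=I_b$ is a functional of $X$, and hence so is $B$. □

REMARK 13. If $b\in L^2(Q)$ is divergence-free, the backward condition in (A2) is automatic. Indeed, let $(X,B)$ solve (1) in the usual sense, and satisfy (A1) and the first half of (A2). Then (19) is the usual Itô formula, and (20) holds with $\|b-\tilde b\|_2$ in place of its first two terms. The third step shows that $(X,B)$ has the law of the solution of Theorem 10, so it is that strong solution. This applies to every finite-energy weak solution $b$ of the incompressible Euler equations.

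5.3. *The case of Hölder drifts.* When $p=\infty$, no starting point has to be excluded.

THEOREM 14. *Let $\alpha>-\gamma$ and let $b\in\mathcal B^\alpha_\infty$ be divergence-free. For every $x\in\mathbb T$, there is a law $\mathbb P_x$ with the following property. Let $x_n\to x$, and let $b^n$ be regular divergence-free fields converging to $b$ in $\mathcal B^a_\infty$ for some $a>-\gamma$. Then the classical solutions $(X^n,B)$ with drifts $b^n$, started from $x_n$, converge in law to $\mathbb P_x$.*

*Equation (7) holds under $\mathbb P_x$, and $\int_{\mathbb T}\mathbb P_x\,dx$ is the law of the unique incompressible solution.*

PROOF. We may assume that $a<\alpha$. It suffices to prove convergence when $\sum_n\|b^n-b\|_{a,\infty}<\infty$. Indeed, interlacing two such sequences shows that the limit depends only on $b$ and $x$, and the general case follows by extracting subsequences.

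Choose $\beta\in(1,\gamma)$ and $\kappa\in(0,1/4)$ with $a+\beta(1-4\kappa)>0$. In (6), set $\Gamma=B-V^0$, which is independent of $V^0$.

*First step.* For $f\in\mathcal B^a_\infty$, set $\mathcal Tf(t,z)=\sum_j\int_0^tf_j(r,z+\Gamma_r)\,dr$. Let $|\!|\!|\cdot|\!|\!|$ be the norm of $C^{1/2+\kappa}([0,1];C(\mathbb T))$. We claim that

$$\mathrm E\,|\!|\!|\mathcal Tf|\!|\!|\le C\|f\|_{a,\infty}.\tag{21}$$

Let $U$ be uniform and independent of $\Xi$, and take $X=U+\Gamma$. The process $X-R-\sum_{k\ge1}V^k$ is then constant in time, uniform, and independent of $\Xi$. So Proposition 4, Proposition 5 for $k\ge1$, and hence (13), hold for this $X$ with the same proofs.

Let $g^j_{s,t}(z)=\int_s^tf_j(r,z+\Gamma_r)\,dr$. We interpolate (13) with the bound $|g^j_{s,t}|\le(t-s)\|f_j\|_\infty$, and we use Bernstein's inequality $\|g^j_{s,t}\|_\infty\le C2^{jd/m}\|g^j_{s,t}\|_m$. This gives

$$\big\|\,\|g^j_{s,t}\|_\infty\big\|_{L^m}\le C2^{j(d/m-a-\beta(1-4\kappa))}(t-s)^{1/2+2\kappa}\|f\|_{a,\infty}.$$

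For large $m$, Kolmogorov's criterion and a summation over $j$ yield (21).

In particular, $|\!|\!|\mathcal Tb^n-\mathcal Tb|\!|\!|\to0$ a.s. From now on we condition on $\Gamma$, and we extend $\mathcal Tf$ to $t\in\mathbb R$ by constants.

*Second step.* Let $(\Lambda_i)$ be a Littlewood–Paley decomposition on $\mathbb R\times\mathbb T$ for the parabolic scaling. Let $\mathcal C^e$ be the space with norm $\|g\|_{(e)}=\sup_i2^{ie}\|\Lambda_ig\|_\infty$. Moving the time derivative onto the kernel of $\Lambda_i$, we see that

$$\|\partial_t\mathcal Tf\|_{(2\kappa-1)}\le C|\!|\!|\mathcal Tf|\!|\!|.$$

If $F$ is divergence-free, then

$$\|F\cdot\nabla u\|_{(2\kappa-1)}\le C\|F\|_{(2\kappa-1)}\|u\|_{(1+\kappa)}.\tag{22}$$

Indeed, the two paraproducts satisfy this bound because $\nabla u\in\mathcal C^\kappa$. The resonant term is the divergence of the resonant product of $F$ and $u$, which belongs to $\mathcal C^{3\kappa}$. (These are Bony's estimates, [2], Chapter 2; their proofs are unchanged for the parabolic scaling.)

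For $\rho\ge1$, the operator $(\rho-\partial_t-\nu_0\Delta)^{-1}$ has norm at most $C(\rho+4^i)^{-1}$ on the $i$th block. It thus maps $\mathcal C^{2\kappa-1}$ to $\mathcal C^{1+\kappa}$ with norm at most $C\rho^{-\kappa/2}$. Hence, if $\rho$ is large in terms of $\|F\|_{(2\kappa-1)}$, the equation

$$\rho u=\partial_tu+\nu_0\Delta u+F\cdot\nabla u+g\tag{23}$$

has a unique solution in $\mathcal C^{1+\kappa}$, by contraction. This solution depends continuously on $(F,g)$ and satisfies $\|u\|_{(1+\kappa)}\le C\rho^{-\kappa/2}\|g\|_{(2\kappa-1)}$.

When $F$ and $g$ are bounded together with all their spatial derivatives, $u$ is the bounded solution given by the Feynman–Kac formula. It is then smooth in space and Lipschitz in time.

*Third step.* Let $F^n=\partial_t\mathcal Tb^n$. Lifted to $\mathbb R^d$, the process $Z^n=X^n-\Gamma$ solves

$$dZ^n=F^n(t,Z^n)\,dt+dV^0.$$

Let $u^n$ solve (23) with $F=g=F^n$. We take $\rho$ independent of $n$, and so large that $|\nabla u^n|\le1/2$. Then $u^n$ and $\nabla u^n$ converge uniformly. The maps $h^n_t(z)=z+u^n(t,z)$ are diffeomorphisms, and Itô's formula gives

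$$d\,h^n_t(Z^n_t)=\rho\,u^n(t,Z^n_t)\,dt+\big(I+\nabla u^n(t,Z^n_t)\big)\,dV^0_t.$$

This is an equation for $h^n(Z^n)$ whose coefficients are bounded and continuous and converge uniformly. The limiting diffusion matrix is uniformly invertible. The limiting equation is therefore unique in law ([25], Theorem 7.2.1), jointly with its driving noise.

By tightness, $(h^n(Z^n),V^0)$ converges in law given $\Gamma$. The same then holds for $(X^n,B)$. Integrating over $\Gamma$, we obtain $\mathbb P_x$.

*Fourth step.* Solve (23) with $F=F^n$ and $g=\partial_t\mathcal T(b^n-S_Jb)$, and apply Itô's formula to the solution along $Z^n$. With Doob's inequality, we find

$$\mathrm E\Big[\sup_t\Big|\int_0^t(b^n-S_Jb)(r,X^n_r)\,dr\Big|\ \Big|\ \Gamma\Big]\le C\rho\,|\!|\!|\mathcal T(b^n-S_Jb)|\!|\!|.$$

By (21), the right-hand side tends to $0$ in probability as $n\to\infty$ and then $J\to\infty$. This gives (7) under $\mathbb P_x$. The last assertion follows by integrating over $x$ and applying Theorems 8 and 12. □

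EXAMPLE 15. Let $b$ be the divergence-free projection of a spatial white noise on $\mathbb T$, independent of $B$. Its Hölder regularity is any $\alpha<-d/2$. Theorem 14 applies as soon as $H<1/d$, whereas the condition $\alpha>\frac12-\gamma$ of [5] requires $H<1/(d+1)$. For $d=2$, $b$ is the curl of the Gaussian free field, and every $H<1/2$ is covered.

REMARK 16. By Proposition 9, the range of Theorem 8 is optimal, and so are those of Theorem 12 for $p=\infty$ and of Theorem 14. We do not claim that Theorem 12 is optimal for finite $p$; for $p$ close to $2$, Theorem 10 gives more. With $H=1/2$ substituted formally, its condition becomes that of [14], apart from the endpoint. The restriction to $H<1/2$ comes from Lemma 1, since no Ornstein–Uhlenbeck process can be split off from a noise with zero quadratic variation.
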